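\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ball}{\mathsf{B}}
\newcommand{\sph}{\mathsf{S}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}
\title{Strong Spatial Mixing, Local Treewidth, and the Glauber Dynamics}
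\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which bounds on local treewidth allow one to deduce fast mixing of the Glauber dynamics from strong spatial mixing (SSM) on bounded-degree graphs.
\begin{enumerate}
\item SSM implies approximate tensorization of entropy with a constant multiplier, and the optimal $O(n\log n)$ mixing time, whenever the local treewidth is subexponential. A bound at a single constant radius suffices. This covers planar, minor-free and large-girth graphs. It improves Chen's $O(n\log^4 n)$ bound, which needed polynomial local treewidth.
\item Subexponential cannot be relaxed. For all $\kappa,\eps>0$ there are bounded-degree graphs, with balls of size $O(e^{\kappa r})$, on which uniformly random independent sets satisfy SSM while the mixing time is at least $\exp(n^{1-\eps})$. Thus SSM does not imply rapid mixing in general.
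\end{enumerate}
\end{abstract}

\section{Introduction}

A spin system on a graph $G=(V,E)$ assigns spins from a finite set to the vertices according to a \emph{Gibbs distribution}
\[
\mu(\sigma)\propto\prod_{uv\in E}\phi_{uv}(\sigma_u,\sigma_v)\prod_{v\in V}\psi_v(\sigma_v),
\]
where the weights are non-negative. Our main example is the hardcore model with fugacity $\lambda>0$, in which an independent set $I$ has probability proportional to $\lambda^{|I|}$.

The \emph{Glauber dynamics} repeatedly resamples the spin of a uniformly random vertex given all other spins. Its mixing time is the number of steps needed to come within total variation distance $1/4$ of $\mu$ from the worst start. On $n$-vertex graphs of bounded degree the best possible order is $n\log n$ \cite{HS07}. This order is attained when $\mu$ satisfies \emph{approximate tensorization (AT) of entropy},
\[
\Ent_\mu f\le C_{\mathrm{AT}}\sum_{v\in V}\E_\mu[\Ent_v f]\qquad\text{for all }f\ge0,
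\]
with a constant multiplier $C_{\mathrm{AT}}$. Here $\Ent_v f$ is the entropy of $f$ given all spins but $\sigma_v$.

\emph{Strong spatial mixing (SSM)} says that, under any conditioning, the effect on a spin of changing distant spins is exponentially small in the distance. It has long been known to imply fast mixing on lattices and other graphs of slow growth \cite{SZ92,Ces01,DSVW04,GMP05}. Chen, Liu, Mani and Moitra \cite{CLMM23} attribute to Weitz \cite{Wei04} the conjecture that SSM and rapid mixing are equivalent, and note that no black-box implication is known on general graphs.

Two results go beyond slow growth. Chen \cite{Che24}, following a counting algorithm of Yin and Zhang \cite{YZ13}, proved that SSM gives mixing time $O(n\log^4n)$ on bounded-degree planar graphs. His theorem holds whenever balls of radius $r$ have treewidth polynomial in $r$, and the bound becomes $O(n\log^3 n)$ under polynomial growth. We know of no later improvement for planar graphs. For graphs of large girth, \cite{CLMM23} obtains $O(n\log n)$ mixing from SSM together with a second input, the decay of total influence on trees.

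Our first theorem reaches the optimal bound in both settings from SSM alone. The two regularity conditions in it are standard (Section~\ref{sec:pre}) and always hold for the hardcore model.

\begin{theorem}\label{thm:fast}
For all $\Delta\ge3$, $b>0$, $C\ge1$ and $\delta\in(0,1]$ there are $\kappa=\kappa(\Delta,\delta)>0$ and $R_0=R_0(\Delta,b,C,\delta)$ with the following property. Let $\mu$ be a totally connected, $b$-marginally bounded Gibbs distribution satisfying $\mathrm{SSM}(C,\delta)$ on an $n$-vertex graph of maximum degree at most $\Delta$. Suppose that, for some integer $R\ge R_0$, every ball of radius $R$ induces a subgraph of treewidth at most $e^{\kappa R}$. Then $\mu$ satisfies AT of entropy with multiplier $O(1)$, and the Glauber dynamics has mixing time $O(n\log n)$. The implied constants depend only on $\Delta,b,R$.
\end{theorem}

\begin{corollary}\label{cor:classes}
For totally connected, marginally bounded spin systems of bounded degree, SSM implies $O(n\log n)$ mixing on planar graphs, on graphs excluding any fixed minor, on graphs whose balls of radius $r$ have treewidth $e^{o(r)}$, and on graphs of girth at least $2R_0+2$.
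\end{corollary}

One would like to remove the hypothesis on the graph altogether. Our second theorem shows that this is impossible, even for the hardcore model and even if polynomial mixing is all we ask for.

\begin{theorem}\label{thm:slow}
For all $\kappa,\eps>0$ there are constants $\Delta,a,C,\delta>0$ and arbitrarily large graphs $G$ of maximum degree at most $\Delta$ such that, with $n=|V(G)|$:
\begin{enumerate}[(1)]
\item every ball of radius $r$ has at most $ae^{\kappa r}$ vertices;
\item the hardcore model on $G$ with $\lambda=1$ satisfies $\mathrm{SSM}(C,\delta)$;
\item its Glauber dynamics has mixing time at least $\exp(n^{1-\eps})$.
\end{enumerate}
\end{theorem}

The two theorems give an exact dichotomy. Let $w:\mathbb N\to[1,\infty)$, and consider bounded-degree graphs whose balls of radius $r$ have treewidth $O(w(r))$. Then SSM for the hardcore model implies optimal mixing on all such graphs if and only if $\liminf_{r}r^{-1}\log w(r)=0$. Otherwise it does not even imply polynomial mixing.

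We use the usual definition of SSM, as in \cite{Che24,CLMM23}, with distances measured in $G$. Theorem~\ref{thm:slow} makes no claim about the stronger property in which distances are measured after deleting the pinned vertices. We do not know whether that property suffices on all bounded-degree graphs.

For Theorem~\ref{thm:fast} we bound influences, where \cite{Che24} factorizes entropy recursively. SSM bounds the response of a spin to a field on a distant boundary, and the total influence is the derivative of this response. On a tree the second derivative is controlled by total influences at shorter distances. Landau's inequality between a function and its first two derivatives then yields a recursion that improves itself. Its cost is only polynomial in the width of a tree-partition. We conclude with the coupling of \cite{CLMM23} and spectral independence \cite{ALO20,CLV21}.

For Theorem~\ref{thm:slow} we build a hierarchical Ising model, in the spirit of Dyson \cite{Dys69}, that is barely supercritical at every level. The spins order collectively, but the bias of each one is polynomially small in the size of the level. Very weak extra connections make the diameter logarithmic, so this bias is exponentially small in the distance. An inequality of Ding, Song and Sun \cite{DSS23} handles arbitrary pinnings.

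\paragraph{Paper organization.}
Section~\ref{sec:pre} fixes notation and lists the results we quote. Section~\ref{sec:tilt} contains the influence bound on trees. Theorems~\ref{thm:fast} and~\ref{thm:slow} are proved in Sections~\ref{sec:fast} and~\ref{sec:slow}. Section~\ref{sec:proofs} supplies the proofs of four auxiliary lemmas.

\section{Preliminaries}\label{sec:pre}

\subsection{Spin systems}

We write $\ball(v,r)$ and $\sph(v,r)$ for the ball and the sphere of radius $r$ around $v$. A \emph{pinning} $\eta$ is a configuration of positive probability on a set of vertices. The conditional distribution is $\mu^\eta$, and its marginal at $v$ is $\mu_v^\eta$. We call $\mu$ \emph{totally connected} if the Glauber dynamics of every $\mu^\eta$ is irreducible. We call it \emph{$b$-marginally bounded} if every nonzero probability $\mu_v^\eta(c)$ is at least $b$. The hardcore model has both properties, with $b=\min\{1,\lambda\}(1+\lambda)^{-\Delta-1}$.

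\begin{definition}[Strong spatial mixing]
The distribution $\mu$ satisfies $\mathrm{SSM}(C,\delta)$ if
\[
\dtv(\mu_v^\tau,\mu_v^\xi)\le Ce^{-\delta\,\dist_G(v,W)}
\]
whenever $\tau,\xi$ are pinnings of the same set $\Lambda\not\ni v$ that agree outside $W\subseteq\Lambda$.
\end{definition}

\begin{remark}
In \cite{Che24} the bound is placed on $|\mu_v^\tau(c)/\mu_v^\xi(c)-1|$, which implies the version above. For the hardcore model this ratio can be infinite at distance $1$. At distances at least $2$ the two versions are equivalent, by marginal boundedness. So both of our theorems apply to either version.
\end{remark}

\begin{lemma}\label{lem:ratio}
Let $\mu$ be $b$-marginally bounded and satisfy $\mathrm{SSM}(C,\delta)$. Put $C_1=4C/b$, and let $r_0\ge1$ be least with $Ce^{-\delta r_0}\le b/2$. Suppose $\dist_G(S,W)\ge r\ge r_0$. For every pinning $\eta$, all configurations $\alpha,\alpha'$ on $S$ feasible under $\eta$, and every configuration $\omega$ on $W$,
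\[
\mu^\eta(\omega\mid\alpha)\le\exp\big(C_1|S|e^{-\delta r}\big)\,\mu^\eta(\omega\mid\alpha').
\]
\end{lemma}

The proof is in Section~\ref{sec:proofs}.

\subsection{Coupling independence}

Let $W_1$ be the Wasserstein distance for the Hamming metric. Following \cite{CZ23}, we call $\mu$ \emph{$\DD$-coupling independent} if $W_1(\mu^{\eta,v\gets c},\mu^{\eta,v\gets c'})\le\DD$ for every pinning $\eta$, every unpinned $v$, and all feasible spins $c,c'$ at $v$. All influence matrices then have absolute row sums at most $2\DD$, so $\mu$ is $2\DD$-spectrally independent. The main theorem of \cite{CLV21} (see also \cite{BCC22}) therefore gives the following.

\begin{theorem}[\cite{CLV21,BCC22}]\label{thm:CLV}
Let $\mu$ be a totally connected, $b$-marginally bounded, $\DD$-coupling independent Gibbs distribution on an $n$-vertex graph of maximum degree at most $\Delta$. Then $\mu$ satisfies AT of entropy with multiplier $O_{\Delta,b,\DD}(1)$, and the mixing time is $O_{\Delta,b,\DD}(n\log n)$.
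\end{theorem}

\subsection{Tree-partitions}

A \emph{tree-partition} of a graph is a partition of its vertices into bags $B_x$, indexed by the nodes of a tree $T$, such that adjacent vertices lie in equal or adjacent bags.

\begin{theorem}[Distel and Wood {\cite[Theorem 2]{DW22}}]\label{thm:DW}
A graph of treewidth less than $t$ and maximum degree at most $\Delta$ has a tree-partition with bags of size at most $18t\Delta$ whose tree has maximum degree at most $6\Delta$.
\end{theorem}

\subsection{The Ising model}

The ferromagnetic Ising model with couplings $J_{xy}\ge0$ and fields $h_x\in[-\infty,\infty]$ gives $\sigma\in\{\pm1\}^V$ weight $\exp(\sum J_{xy}\sigma_x\sigma_y+\sum h_x\sigma_x)$. An infinite field pins the spin. We write $\av{\cdot}_h$ for expectation and $\av{f;g}$ for covariance, and call $\av{\sigma_z}$ the magnetization of $z$. A superscript $W,\pm$ means that all spins in $W$ are set to $\pm1$. We use the following facts.

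\begin{enumerate}[({I}1)]
\item (Griffiths and FKG; see \cite{FV17}.) If $h\ge0$, expectations of products of spins are non-negative and nondecreasing in all couplings and fields, and any two such products are positively correlated. For arbitrary $h$, the measure is stochastically increasing in the boundary condition.
\item (GHS \cite{GHS70}.) If $h\ge0$, then $\av{\sigma_z;\sigma_x\sigma_y}\le\av{\sigma_z;\sigma_x}\av{\sigma_y}+\av{\sigma_z;\sigma_y}\av{\sigma_x}$.
\item (Fisher \cite{Fis67}.) $\av{\sigma_x\sigma_y}_0\le\sum_\gamma\prod_{e\in\gamma}\tanh J_e$, summed over self-avoiding paths $\gamma$ from $x$ to $y$.
\item (Ding, Song and Sun \cite[Theorem 1.1]{DSS23}.) For arbitrary fields $h$ outside $W$, we have $\av{\sigma_z}_h^{W,+}-\av{\sigma_z}_h^{W,-}\le2\av{\sigma_z}_0^{W,+}$.
\item (Direct computation.) Take a path from $x$ to $y$ whose inner vertices have degree two and no field. Summing them out leaves one edge with $\tanh J=\prod_e\tanh J_e$. For an inner vertex $z$, the conditional mean of $\sigma_z$ given $\sigma_x,\sigma_y$ is $a\sigma_x+a'\sigma_y$ with $a,a'\in[0,1]$.
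\end{enumerate}

We also need a mean-field upper bound and a concentration inequality. Both are of a familiar kind, and both are proved in Section~\ref{sec:proofs}. Part (2) below integrates a differential inequality of the type used in \cite{ABF87}.

\begin{lemma}\label{lem:MF}
Consider an Ising model with finite fields $h\ge0$.
\begin{enumerate}[(1)]
\item For every $z$, we have $\av{\sigma_z}_h\le\tanh\big(\sum_x\av{\sigma_z\sigma_x}_0\,h_x\big)$.
\item Let $\MM$ be a matching of edges with coupling $J$. For each matched vertex $x$, let $x'$ be its partner and let $t_x\ge0$. Let $\av{\cdot}^*$ be the model obtained by deleting $\MM$ and adding the field $Jt_{x'}$ at each matched $x$. If $\av{\sigma_x}^*\le t_x$ for all matched $x$, then $\av{\sigma_z}_h\le\av{\sigma_z}^*$ for all $z$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:conc}
Let $\pi$ be a uniform bijection between two finite sets, and let $\xi_x$ be i.i.d.\ Bernoulli variables independent of $\pi$. Let $Y=\sum_x\xi_x\,a(x,\pi(x))$, where $|a|\le1$ and $x$ runs over $k$ fixed points. Then $\E e^{\theta(Y-\E Y)}\le e^{2\theta^2k}$ for all real $\theta$. Hence each tail of $Y-\E Y$ at $s>0$ has probability at most $e^{-s^2/(8k)}$.
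\end{lemma}

\section{Tilting Approach for Total Influence}\label{sec:tilt}

In this section and the next, $\mu$ is $b$-marginally bounded and satisfies $\mathrm{SSM}(C,\delta)$. For a node $x$ of a rooted tree, $L_r(x)$ denotes the set of its descendants $r$ levels below it. The next proposition turns SSM into a bound on a \emph{sum} of influences over a level, however slow the decay rate is compared with the branching.

\begin{proposition}\label{prop:tree}
Let $\eta$ be a pinning and let $U$ contain all unpinned vertices. Let $T$ be a tree with root $o$ in which every node has at most $D\ge2$ children. Let $(B_x)_{x\in T}$ partition $U$ into possibly empty bags of size at most $w\ge1$, with
\begin{equation}\label{eq:lip}
\dist_G(B_x,B_y)\ge\dist_T(x,y)\qquad\text{for all }x,y.
\end{equation}
Put $X_x=\sigma_{B_x}$. There are $\gamma=\gamma(D,\delta)>0$ and $c=c(D,b,C,\delta)$ such that, for all $r\ge0$ and all feasible values $\alpha,\alpha'$ of $X_o$,
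\[
\sum_{y\in L_r(o)}\dtv\big(\mu^\eta(X_y\in\cdot\mid X_o=\alpha),\,\mu^\eta(X_y\in\cdot\mid X_o=\alpha')\big)\le c\,w^\gamma e^{-\delta r/3}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:lip}, under $\mu^\eta$ the variables $X_x$ form a Markov random field on $T$. An \emph{$(x,r)$-tilt} is a distribution
\[
\nu\propto\mu^\eta\cdot\prod_{y\in L_r(x)}f_y(X_y)
\]
with all $f_y>0$. It is again a Markov random field on $T$, with the same support. Define
\begin{equation}\label{eq:I}
I(r)=\sup\sum_{y\in L_r(x)}\dtv\big(\nu(X_y\in\cdot\mid X_x=\alpha),\,\nu(X_y\in\cdot\mid X_x=\alpha')\big),
\end{equation}
the supremum being over nodes $x$, $(x,r)$-tilts $\nu$, and feasible $\alpha,\alpha'$. Clearly $I(r)\le D^r$.

For an $(x,r)$-tilt and $0\le s\le r$, the Markov property has two consequences.
\begin{enumerate}[(i)]
\item If $u\in L_s(x)$, the law of the subtree of $u$ given $X_u$ is the same as under some $(u,r-s)$-tilt. Indeed, only the factors $f_y$ in that subtree matter.
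\item The joint law of $X_x$ and $(X_u)_{u\in L_s(x)}$ is the same as under some $(x,s)$-tilt. Indeed, replace the product of the factors in the subtree of $u$ by its $\mu^\eta$-expectation given $X_u$.
\end{enumerate}

We claim that for $r\ge r_0$,
\begin{equation}\label{eq:rec}
I(r)^2\le4C_1we^{-\delta r}Q,\qquad\text{where }Q=D\sum_{s=1}^rI(s-1)\,I(r-s)^2.
\end{equation}
Fix $x,\nu,\alpha,\alpha'$. For $y\in L_r(x)$, let $g_y(X_y)$ be the indicator of an event attaining the total variation distance in \eqref{eq:I}, chosen to be more likely under $\alpha$. Put $M=\sum_yg_y(X_y)$ and
\[
\Phi(\theta)=\log\E_\nu[e^{\theta M}\mid X_x=\alpha]-\log\E_\nu[e^{\theta M}\mid X_x=\alpha'].
\]
Then $\Phi(0)=0$, and $\Phi'(0)$ is the sum in \eqref{eq:I}.

\emph{Bounding $\Phi$.} By \eqref{eq:lip} and Lemma~\ref{lem:ratio}, every positive function $F$ of $(X_y)_{y\in L_r(x)}$ satisfies
\[
\big|\log\E_{\mu^\eta}[F\mid X_x=\alpha]-\log\E_{\mu^\eta}[F\mid X_x=\alpha']\big|\le C_1we^{-\delta r}.
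\]
Applying this to $F=\prod f_y$ and to $F=e^{\theta M}\prod f_y$ gives $|\Phi(\theta)|\le2C_1we^{-\delta r}$ for all $\theta$.

\emph{Bounding $\Phi''$.} We have
\[
\Phi''(\theta)=\Var(M\mid X_x=\alpha)-\Var(M\mid X_x=\alpha'),
\]
computed under the distribution proportional to $\nu e^{\theta M}$. This is another $(x,r)$-tilt, and we work under it. For $u\in L_s(x)$ with $1\le s\le r$, let $\hat u$ be the parent of $u$ and let $M_u$ be the part of $M$ in the subtree of $u$. Set
\[
\psi_u(X_{\hat u})=\Var\big(\E[M_u\mid X_u]\bigm|X_{\hat u}\big).
\]
By (i), the values of $\E[M_u\mid X_u]$ lie in an interval of length $I(r-s)$, so $0\le\psi_u\le I(r-s)^2$. Subtrees of different children are independent given the parent. Applying the law of total variance at each level therefore gives
\[
\Var(M\mid X_x)=\sum_{s=1}^r\sum_{u\in L_s(x)}\E[\psi_u(X_{\hat u})\mid X_x].
\]
When $X_x$ changes from $\alpha$ to $\alpha'$, the term of $u$ changes by at most $I(r-s)^2$ times the total variation distance between the two laws of $X_{\hat u}$. By (ii), these distances sum to at most $D\,I(s-1)$ over $u\in L_s(x)$. Hence $|\Phi''|\le Q$ everywhere.

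Taylor's theorem now gives $\theta\Phi'(0)\le2C_1we^{-\delta r}+Q\theta^2/2$ for all $\theta>0$. Optimizing over $\theta$ proves \eqref{eq:rec}.

\emph{Solving the recursion.} Suppose $I(r)\le\Gamma e^{ar}$ for all $r\ge0$, where $a\ge0$ and $\Gamma\ge1$. Then $Q\le Dr\Gamma^3e^{2ar}$. Since $\sqrt r\,e^{-\delta r/6}$ is bounded, \eqref{eq:rec} gives
\[
I(r)\le c_0\,w^{1/2}\,\Gamma^{3/2}\,e^{(a-\delta/3)r}
\]
for $r\ge r_0$, with $c_0=c_0(D,b,C,\delta)\ge1$. After enlarging $c_0$, the assumed bound gives the same for $r<r_0$.

Start from $\Gamma=1$ and $a=j\delta/3$, where $j=\lceil3\log D/\delta\rceil$, and apply this step $j+1$ times. The result is $I(r)\le cw^\gamma e^{-\delta r/3}$ with $\gamma=(3/2)^{j+1}-1$. Since $\mu^\eta$ is itself an $(o,r)$-tilt, the proposition follows.
\end{proof}

\section{Optimal Mixing for Graphs of Subexponential Local Treewidth}\label{sec:fast}

For a pinning $\eta$, an unpinned vertex $v$ and feasible spins $c,c'$, put
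\[
\mathrm{Inf}_k(\eta,v,c,c')=\sum_{u\in\sph(v,k)}\dtv\big(\mu_u^{\eta,v\gets c},\mu_u^{\eta,v\gets c'}\big).
\]
It is enough to make this small at one radius. The following lemma is essentially the local coupling of \cite{CLMM23}; we reprove it in Section~\ref{sec:proofs} in the form we need.

\begin{lemma}\label{lem:couple}
Let $k\ge1$, and suppose $\mathrm{Inf}_k(\eta,v,c,c')\le\eps$ for all $\eta,v,c,c'$. If $\eps<b$ and $\eps(1+k\log\Delta)\le1/2$, then $\mu$ is $2\Delta^{k+1}$-coupling independent.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Let $D=6\Delta$, take $\gamma$ from Proposition~\ref{prop:tree}, and set
\[
\delta_1=\frac{\delta^3}{24\log\Delta\log D},\qquad\kappa=\frac{\delta_1}{2\gamma+2},\qquad k=\Big\lfloor\frac{\delta R}{4\log\Delta}\Big\rfloor.
\]
Below, implied constants depend only on $\Delta,b,C,\delta$, and $R$ is large in terms of these. In particular $1\le k\le R/4$.

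Fix $v$ and let $U=\ball(v,\lfloor R/2\rfloor)$. By Theorem~\ref{thm:DW}, $G[\ball(v,R)]$ has a tree-partition with bags of size at most $w=36\Delta e^{\kappa R}$ and tree degree at most $D$. Root the tree at the bag of $v$, and intersect all bags with $U$. A shortest path of $G$ between two vertices of $U$ stays inside $\ball(v,R)$, so \eqref{eq:lip} holds.

\emph{Case 1: $\eta$ pins all of $V\setminus U$.} Let $s=\lceil\delta k/(2\log D)\rceil$. The bags of depth less than $s$ contain at most $wD^s\le wDe^{\delta k/2}$ vertices. By SSM, each of these contributes at most $Ce^{-\delta k}$ to $\mathrm{Inf}_k$.

Conditioning on $\sigma_v$ is a mixture of conditionings on the root bag. By convexity and Proposition~\ref{prop:tree}, the bags of depth $r\ge s$ contribute $O(w^{\gamma+1}e^{-\delta r/3})$ for each $r$. Thus
\[
\mathrm{Inf}_k=O\big(we^{-\delta k/2}+w^{\gamma+1}e^{-\delta s/3}\big)=O\big(w^{\gamma+1}e^{-\delta_1R}\big)=O\big(e^{-\delta_1R/2}\big).
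\]

\emph{Case 2: $\eta$ is arbitrary.} By Lemma~\ref{lem:ratio} with $S=\{v\}$, the laws of $\sigma_{V\setminus U}$ under $\mu^{\eta,v\gets c}$ and $\mu^{\eta,v\gets c'}$ have the same support and are within total variation distance $C_1e^{-\delta R/2}$. Couple them optimally. If the outcomes agree we are in Case 1. Otherwise we bound the sum by $|\sph(v,k)|\le\Delta^k\le e^{\delta R/4}$. This gives
\[
\mathrm{Inf}_k=O\big(e^{-\delta_1R/2}+e^{-\delta R/4}\big).
\]
For $R\ge R_0$ this meets the requirements of Lemma~\ref{lem:couple}. So $\mu$ is $2\Delta^R$-coupling independent, and Theorem~\ref{thm:CLV} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classes}]
If the local treewidth is $e^{o(r)}$, the hypothesis of Theorem~\ref{thm:fast} holds for some constant $R$. A bounded-degree graph excluding a fixed minor is a subgraph of the strong product of a bounded-treewidth graph with a path \cite{DEM22}. Its balls of radius $r$ therefore have treewidth $O(r)$. This includes planar graphs. If the girth is at least $2R_0+2$, balls of radius $R_0$ induce trees.
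\end{proof}

\section{Slow Mixing under SSM for Graphs of Exponential Growth}\label{sec:slow}

We first construct an Ising model and then encode it by independent sets. Until the encoding in Section~\ref{sec:hc}, every edge has coupling $\artanh(1/3)$, and fields are zero unless stated otherwise.

\subsection{The construction}

\begin{definition}[Gadget]
Let $m$ be even and $p=2^m$. An \emph{$m$-gadget} is a graph $H$ on at most $p^2$ vertices, with a root $o$ and a set $P\not\ni o$ of $p$ \emph{terminals}, such that:
\begin{itemize}
\item every vertex is within distance $3m$ of $o$;
\item the average $M=\frac1p\sum_{u\in P}\sigma_u$ satisfies $\av{M^2}\ge p^{-1/100}$.
\end{itemize}
\end{definition}

Fix an integer $A\ge1200$. Given an $m$-gadget $H$, let $N=p^A$ and form $H'$ as follows.
\begin{enumerate}
\item Take $N$ \emph{left} and $N$ \emph{right} copies of $H$.
\item Choose a partial matching $\MM$ between left and right terminals. Join each matched pair by a new path of length $\ell$, called a \emph{wire}.
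\item Take a complete binary tree with $2N$ leaves. Join its leaves to the roots of the $2N$ copies by disjoint new paths of length $Am$, called \emph{stems}. Attach a pendant vertex $o'$ to the top of the tree.
\end{enumerate}
The root of $H'$ is $o'$, and its terminals are the roots of the left copies. Let $\bar\sigma$ be the average spin over the $Np$ terminals of the left copies of $H$.

\begin{lemma}\label{lem:amp}
If $m$ is large enough in terms of $A$, one can choose $\ell\in[m/2,m]$ and $\MM$ so that $H'$ is an $Am$-gadget with at most $Np^3$ vertices, and:
\begin{enumerate}[(a)]
\item $\Pr(|\bar\sigma|\le p^{-1/2})\le\exp(-Np^{-1/4})$ in $H'$;
\item if the field $N^{-1/2}$ is applied at the root and at every terminal of $H'$, then every vertex of $H'$ has magnetization at most $p^{-1/50}$.
\end{enumerate}
\end{lemma}

We prove this in Section~\ref{sec:amp}. Fix a large even $m_0$ and let $H_0$ be the star with $2^{m_0}$ leaves, rooted at its center, with the leaves as terminals. Here $\av{M^2}\ge1/9$, so $H_0$ is an $m_0$-gadget. Put $H_{k+1}=H_k'$ and $m_k=A^km_0$.

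A terminal of a copy of $H_k$ later receives at most one wire. Its root later receives at most one stem and one wire. No other vertex of the copy receives anything. We conclude the following about $H_K$.
\begin{itemize}
\item The star centers have degree at most $2^{m_0}+2$. All other degrees are at most $3$.
\item A copy of $H_k$ is attached to the rest of $H_K$ only by paths starting at its root or terminals, at most two per vertex. Each such path has length at least $m_k/2$, has inner vertices of degree two, and ends outside the copy.
\end{itemize}

\begin{lemma}\label{lem:decay}
There are $C',\delta'>0$, independent of $K$, with the following property. If $z\in H_K$ and all vertices at distance at least $r$ from $z$ are pinned to $+$, then $\av{\sigma_z}\le C'e^{-\delta'r}$.
\end{lemma}

\begin{proof}
We may assume $r\ge8m_1$, by the choice of $C'$. We may also assume $r\le6m_K$, since otherwise nothing is pinned. Let $k$ be largest with $8m_k\le r$. Then $1\le k<K$ and $m_{k-1}>r/(8A^2)$. Put $d=\lfloor m_{k-1}/200\rfloor$.

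Suppose first that a vertex $u$ in some copy of $H_k$ is within distance $d$ of $z$. The copy and the first $m_k/2$ edges of its attached paths lie within distance $d+6m_k+m_k/2<r$ of $z$, so they are unpinned. Pin to $+$ the vertex at distance $m_k/2$ along each attached path. By (I1) this only increases $\av{\sigma_u}$. By (I5) it isolates the copy, leaving fields at most $2\artanh(3^{-m_k/2})\le2^{-m_k/2}$ at its root and terminals. Lemma~\ref{lem:amp}(b) gives $\av{\sigma_u}\le2^{-m_{k-1}/50}$.

Back in the original model, (I1) and (I5) give $\av{\sigma_u}\ge\av{\sigma_u\sigma_z}\av{\sigma_z}\ge3^{-d}\av{\sigma_z}$. Hence $\av{\sigma_z}\le2^{-m_{k-1}/100}$.

Otherwise, all vertices within distance $d$ of $z$ have degree at most $3$. Pin all vertices at distance at least $d$ to $+$ and identify them. Then (I3) gives
\[
\av{\sigma_z}\le\sum_{j\ge d}3\cdot2^{j-1}3^{-j}=\tfrac92(2/3)^d.
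\]
Both bounds are exponentially small in $r$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:slow}}\label{sec:hc}

Take $A\ge\max\{1200,4/\eps\}$, then $m_0$ as above, and then an integer $s\ge\log(2^{m_0}+2)/\kappa$. Constants may depend on these choices but not on $K$.

\paragraph{The graph.}
Replace every edge of $H_K$ by a path of $2s$ edges. Give these edges the labels $k_e=2j+1$ for $j=s,\dots,3s-1$, and the couplings $\beta_e=\frac12\log k_e$. Call the result $F$. Since
\[
\prod_e\tanh\beta_e=\prod_{j=s}^{3s-1}\frac j{j+1}=\frac13,
\]
the Ising model on $F$ induces the original one on $H_K$. By (I1) and (I5), Lemma~\ref{lem:decay} holds for $F$ with different constants. Indeed, the magnetization of a new vertex is at most the sum of those at the two ends of its path, and distances have been multiplied by $2s$. Balls of radius $r$ in $F$ have size $O((2^{m_0}+2)^{r/(2s)})=O(e^{\kappa r})$.

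We now subdivide and blow up, as is usual in reductions from the Ising model to independent sets (compare \cite{DGGJ04}). The graph $G$ has a clique $Q_v$ of size $\prod_{e\ni v}k_e$ for each vertex $v$ of $F$, and a clique $Q_e$ of size $k_e^2-1$ for each edge $e$. Whenever $v\in e$, all of $Q_v$ is joined to all of $Q_e$. Then $G$ has bounded degree and satisfies (1).

For an independent set $I$, put $\sigma_v=+$ if $I$ meets $Q_v$, and $\sigma_v=-$ otherwise. The number of independent sets giving $\sigma$ is
\[
\prod_{v:\,\sigma_v=+}\ \prod_{e\ni v}k_e\ \cdot\prod_{e=uv:\,\sigma_u=\sigma_v=-}k_e^2.
\]
Each edge contributes $k_e^2$ if its ends agree and $k_e$ if they do not. So for uniform $I$, the configuration $\sigma$ follows the zero-field Ising model on $F$.

\paragraph{Strong spatial mixing.}
Consider a pinning of the hardcore model. Its part in $Q_v$ only changes the weights of $\sigma_v=\pm$, so it acts as a possibly infinite field. Its part in $Q_e$, where $e=uv$, does one of two things. If it occupies a vertex, it forces $\sigma_u=\sigma_v=-$. Otherwise it leaves $j\le k_e^2-1$ free vertices, and $Q_e$ contributes the factor
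\[
\exp\big(\tfrac14\log(1+j)\,(1-\sigma_u)(1-\sigma_v)\big).
\]
Thus under any pinning, $\sigma$ is an Ising model on $F$ with some fields and with couplings in $[0,\beta_e]$. The field at $u$ and the couplings of edges at $u$ depend only on the pinning in $Q_u$ and in the cliques joined to it.

Let $\tau,\xi$ be pinnings of the same set that agree at all distances less than $r$ from an unpinned vertex $z$. We may assume $r\ge10$. Say $z\in Q_v$, or $z\in Q_e$ with $e=vv'$; in the first case put $v'=v$. Let $W$ be the set of vertices of $F$ at distance at least $\lfloor r/2\rfloor-2$ from $v$. The two Ising models have the same conditional distributions given $\sigma_W$.

Given $\sigma$, the probability that $z$ is occupied is a constant in $[0,1]$, the same for $\tau$ and $\xi$, times the indicator of a monotone event. This event is $\{\sigma_v=+\}$ in the first case and $\{\sigma_v=\sigma_{v'}=-\}$ in the second. Compare with the two extreme boundary conditions on $W$ and couple these monotonically. By (I4),
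\[
\dtv(\mu_z^\tau,\mu_z^\xi)\le\sum_{u\in\{v,v'\}}\tfrac12\big(\av{\sigma_u}_h^{W,+}-\av{\sigma_u}_h^{W,-}\big)\le\sum_{u\in\{v,v'\}}\av{\sigma_u}_0^{W,+}.
\]
By (I1), restoring all couplings to $\beta_e$ only increases the last sum. It is then exponentially small in $r$, by Lemma~\ref{lem:decay} for $F$. This proves (2).

\paragraph{The bottleneck.}
Let $p,N,\bar\sigma$ refer to the last step $H_K=H_{K-1}'$. By symmetry and Lemma~\ref{lem:amp}(a), the event $\{\bar\sigma>0\}$ has probability between $1/4$ and $1/2$. One update changes at most one spin $\sigma_v$, so the chain can leave this event only from a state with $0<\bar\sigma\le2/(Np)\le p^{-1/2}$. The conductance is therefore at most $4\exp(-Np^{-1/4})$. By \cite[Theorem 7.4]{LP17}, the mixing time is at least $\frac1{16}\exp(p^{A-1/4})$.

Finally, $n=O(p^{A+3})$ and $(A+3)(1-\eps)\le A-1$. So (3) holds for all large $K$. \qed

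\subsection{Proof of Lemma~\ref{lem:amp}}\label{sec:amp}

Throughout, $p$ is large in terms of $A$. Let $\chi=\av{M^2}_H\in[p^{-1/100},1]$ and $\alpha=p^{-1/10}$.

A wire of length $\ell$ acts as an edge with coupling $J=\artanh(3^{-\ell})$. Consecutive values of $J$ differ by a factor less than $4$, so we can choose $\ell$ with $2\le Jp\chi\le8$. Then $2/p\le J\le8p^{-0.99}$, which implies $m/2\le\ell\le m$. Define $\rho\in(0,1)$ by
\begin{equation}\label{eq:tune}
J\rho\,p\chi=1+\alpha.
\end{equation}
Take a uniform bijection $\pi$ from the left terminals to the right terminals, and keep each pair in $\MM$ independently with probability $\rho$. We show that (a) and (b) each hold with probability $1-o(1)$.

\paragraph{Part (a).}
We compare a first-moment upper bound with a variational lower bound, in the style of the slow-mixing proof of \cite{DFJ02}. Ignore the tree and stems for now. Let $\nu$ be the product of the Ising measures of the $2N$ copies, and let $\HH=J\sum_{xx'\in\MM}\sigma_x\sigma_{x'}$. The model is proportional to $\nu e^{\HH}$. Let $\mathcal B=\{|\bar\sigma|\le p^{-1/2}\}$.

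Fix $\sigma\in\mathcal B$. By \eqref{eq:tune}, the mean of $\HH$ over $\MM$ is at most $(1+\alpha)N|\bar\sigma|/\chi\le2Np^{-0.49}$. Lemma~\ref{lem:conc} gives
\[
\E_\MM e^{\HH}\le\exp(2Np^{-0.49}+2J^2Np)\le\exp(3Np^{-0.49}).
\]
By Markov's inequality, with probability $1-o(1)$,
\begin{equation}\label{eq:mid}
\E_\nu[e^{\HH}\mathbf 1_{\mathcal B}]\le\exp(4Np^{-0.49}).
\end{equation}

For the lower bound, tilt every copy by $e^{\theta M}$ with $\theta=p^{-0.06}$, and call the product measure $\nu_\theta$. Let $\Lambda(\theta)=\log\av{e^{\theta M}}_H$. Since $M$ is symmetric and $|M|\le1$,
\[
\Lambda(\theta)=\chi\theta^2/2+O(\theta^4),\qquad\Lambda'(\theta)=\chi\theta+O(\theta^3),
\]
with absolute constants. Each tilted copy has relative entropy $\theta\Lambda'-\Lambda=\chi\theta^2/2+O(\theta^4)$. Jensen's inequality gives
\[
\log\E_\nu e^{\HH}\ge\E_{\nu_\theta}\HH-N\chi\theta^2-O(N\theta^4).
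\]
The mean of $\E_{\nu_\theta}\HH$ over $\MM$ is
\[
(1+\alpha)N\Lambda'(\theta)^2/\chi\ge(1+\alpha)N\chi\theta^2-O(N\theta^4).
\]
By Lemma~\ref{lem:conc}, it falls below its mean by more than $Np^{-1/2}$ with probability at most $\exp(-N\chi^2/512)$. Now $\alpha\chi\theta^2\ge p^{-0.23}$ and $\theta^4=p^{-0.24}$. So with probability $1-o(1)$,
\begin{equation}\label{eq:Z}
\log\E_\nu e^{\HH}\ge N\big(\alpha\chi\theta^2-O(\theta^4)-p^{-1/2}\big)\ge\tfrac12Np^{-0.23}.
\end{equation}

Summing out the stems and the tree multiplies each weight by a common constant and by a factor between $(1-3^{-Am})^{2N}$ and $(1+3^{-Am})^{2N}$. Since $N=2^{Am}$, this changes probabilities by a factor at most $2$. Now \eqref{eq:mid} and \eqref{eq:Z} give (a).

\paragraph{Part (b).}
For $u\in P$ let $g_u=\av{\sigma_uM}_H\in[0,1]$. These numbers have average $\chi$. Put
\[
y=3\sqrt\alpha,\qquad\zeta=p^{-1/3},\qquad t_u=\tanh(yg_u/\chi+\zeta),
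\]
and use the same values $g_u,t_u$ in every copy. Note that $t_u\le4p^{-1/25}$. By concavity, the average $\bar t$ of the $t_u$ is at most $\tanh(y+\zeta)\le y-y^3/4+\zeta$. Since $\alpha y=y^3/9$ and $\zeta=o(y^3)$,
\begin{equation}\label{eq:sat}
(1+\alpha)\bar t\le y+y^3/9-y^3/4+2\zeta\le y.
\end{equation}

For a terminal $x$ of a copy, let $Y_x=\sum_u\av{\sigma_x\sigma_u}_H\,t_{u'}$. The sum is over the matched terminals $u$ of that copy, and $u'$ is the partner of $u$. By \eqref{eq:tune} and \eqref{eq:sat},
\[
J\,\E Y_x=J\rho\,pg_x\bar t\le yg_x/\chi.
\]
Apply Lemma~\ref{lem:conc} with $k=p$ and take a union bound over the $2p^{A+1}$ terminals. With probability $1-o(1)$, every $x$ has $Y_x\le\E Y_x+p^{3/5}$. Assume this.

Apply the fields in (b) and pin the binary tree to $+$, which only increases magnetizations. Sum out the wires and stems. Each copy now has a field only at its root, of size at most $h=2N^{-1/2}$. In the decoupled model of Lemma~\ref{lem:MF}(2), part (1) of that lemma gives, for every terminal $x$ of a copy,
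\[
\av{\sigma_x}^*\le\tanh(h+JY_x)\le\tanh\big(yg_x/\chi+h+8p^{-0.39}\big)\le t_x.
\]
So Lemma~\ref{lem:MF}(2) applies. Using part (1) once more, every vertex $z$ of every copy satisfies
\[
\av{\sigma_z}\le\av{\sigma_z}^*\le h+Jp\max_ut_u\le33p^{-3/100}.
\]

For $o'$ and the vertices of the binary tree, pin the roots of all copies to $+$ instead. The total field on the tree is then at most $N^{-1/2}+4N3^{-Am}\le N^{-1/3}$. By Lemma~\ref{lem:MF}(1), this bounds each magnetization there. By (I5), inner vertices of wires and stems have magnetization at most $66p^{-3/100}\le p^{-1/50}$. This proves (b).

\paragraph{The graph $H'$ is a gadget.}
Fix $\MM$ satisfying (a) and (b). The graph $H'$ has $N=2^{Am}$ terminals and at most $2Np^2+Npm+2N(Am+2)\le Np^3\le N^2$ vertices. Every vertex is within distance $2Am+2+3m+\ell\le3Am$ of $o'$.

Let $x,x'$ be terminals of left copies with roots $o_i,o_j$. By (I1) and (I5),
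\[
\av{\sigma_{o_i}\sigma_{o_j}}\ge\av{\sigma_{o_i}\sigma_x}\av{\sigma_x\sigma_{x'}}\av{\sigma_{x'}\sigma_{o_j}}\ge3^{-6m}\av{\sigma_x\sigma_{x'}}.
\]
By (a), $\av{\bar\sigma^2}\ge1/(2p)$. Averaging over $x,x'$ shows that the terminal average of $H'$ has second moment at least $p^{-10}/(2p)\ge N^{-1/100}$. \qed

\section{Proofs of Auxiliary Lemmas}\label{sec:proofs}

\subsection{Proof of Lemma~\ref{lem:ratio}}

Let $\omega,\omega'$ be feasible under $\eta$, and suppose $\mu^\eta(\alpha\mid\omega)>0$. Reveal $\alpha$ one vertex at a time. Under $\omega$, each conditional probability is at least $b$. Switching to $\omega'$ changes it by at most $Ce^{-\delta r}$, so multiplies it by at least $1-Ce^{-\delta r}/b\ge\exp(-C_1e^{-\delta r}/2)$. In particular it stays positive, and the next conditioning is feasible.

With $\theta=C_1|S|e^{-\delta r}/2$, we obtain $\mu^\eta(\alpha\mid\omega')\ge e^{-\theta}\mu^\eta(\alpha\mid\omega)$ for all feasible $\omega,\omega'$. Averaging over one of the two gives
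\[
\frac{\mu^\eta(\omega\mid\alpha)}{\mu^\eta(\omega)}=\frac{\mu^\eta(\alpha\mid\omega)}{\mu^\eta(\alpha)}\in[e^{-\theta},e^{\theta}].
\]
The same holds for $\alpha'$, and the lemma follows. \qed

\subsection{Proof of Lemma~\ref{lem:couple}}

Let $\DD\le n$ be the maximum of $W_1(\mu^{\eta,v\gets c},\mu^{\eta,v\gets c'})$ over all $\eta,v,c,c'$. Let $\DD_j$ be the maximum over the cases where at most $j$ vertices of $\sph(v,k)$ are unpinned. A fully pinned sphere separates $v$ from the outside, so $\DD_0\le|\ball(v,k)|\le\Delta^{k+1}$.

Suppose exactly $j\ge1$ vertices of the sphere are unpinned. At one of them, say $u$, the two marginals are within distance $\eps/j<b$, and so have the same support. Couple them optimally, obtaining spins $d,d'$. Pass from $\mu^{\eta,v\gets c,u\gets d}$ to $\mu^{\eta,v\gets c',u\gets d'}$ through $\mu^{\eta,v\gets c',u\gets d}$. The first step costs at most $\DD_{j-1}$. The second costs nothing if $d=d'$, and at most $\DD$ otherwise.

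Hence $\DD_j\le\DD_{j-1}+\eps\DD/j$. Summing over $j\le\Delta^k$ gives
\[
\DD\le\Delta^{k+1}+\eps(1+k\log\Delta)\DD\le\Delta^{k+1}+\DD/2. \qed
\]

\subsection{Proof of Lemma~\ref{lem:MF}}

For (1), write $\artanh\av{\sigma_z}_{sh}=\frac12\log\big(\Pr(\sigma_z=+)/\Pr(\sigma_z=-)\big)$. By (I4) with $W=\{z\}$,
\[
\frac{d}{ds}\artanh\av{\sigma_z}_{sh}=\frac12\sum_xh_x\big(\av{\sigma_x}_{sh}^{z,+}-\av{\sigma_x}_{sh}^{z,-}\big)\le\sum_xh_x\av{\sigma_z\sigma_x}_0.
\]
Integrate over $s\in[0,1]$.

For (2), let $\av{\cdot}_s$ have coupling $sJ$ on $\MM$ and extra field $(1-s)Jt_{x'}$ at each matched $x$. Put $\psi(s)=\max_x(\av{\sigma_x}_s-t_x)_+$, the maximum being over matched $x$. Covariances of spins lie in $[0,1]$, so (I2) gives, for every $z$,
\[
\frac d{ds}\av{\sigma_z}_s\le J\sum_{x\text{ matched}}\av{\sigma_z;\sigma_x}_s\big(\av{\sigma_{x'}}_s-t_{x'}\big)\le2J|\MM|\,\psi(s).
\]
By hypothesis $\psi(0)=0$, so $\psi(s)\le2J|\MM|\int_0^s\psi$. Gr\"onwall's inequality gives $\psi\equiv0$. Therefore every $\av{\sigma_z}_s$ is nonincreasing in $s$. \qed

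\subsection{Proof of Lemma~\ref{lem:conc}}

Expose the pairs $(\pi(x),\xi_x)$ for the $k$ points in turn. The completions of two different outcomes of one step can be coupled so that the bijections differ by at most a transposition. At most two terms of $Y$ then differ. So, given the past, each increment of the Doob martingale lies in an interval of length $4$. Hoeffding's lemma contributes a factor $e^{2\theta^2}$ per step, and the tail bounds follow from Markov's inequality. \qed

\end{document}
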